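\documentclass[11pt,leqno,a4paper]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\sm}[1]{\left(\begin{smallmatrix}#1\end{smallmatrix}\right)}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\std}{std}
\DeclareMathOperator{\diag}{diag}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem*{conj}{Conjecture}
\newtheorem{thmx}{Theorem}
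\renewcommand{\thethmx}{\Alph{thmx}}

\begin{document}

\title[Presentations of quaternion groups up to simple homotopy]{Presentations of quaternion groups up to simple homotopy and the Hofmann--Nicholson conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a two-parameter family of presentations for the quaternion group $Q_{4n}$ and show that, for every $n\ge 2$, it realises all minimal D2 complexes over $Q_{4n}$ up to simple homotopy equivalence. Hofmann and Nicholson conjectured that a different family realises all homotopy types, and proved this for $6\le n\le 8$. We show that their conjecture is false for every $n \ge 9$. We also prove that the Mannan--Popiel presentation is exotic for all $n\ge6$, and that the Hofmann--Nicholson family contains presentations which are homotopy equivalent but not simple homotopy equivalent.
\end{abstract}

\maketitle

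\section{Introduction}

A finite presentation $\PP$ determines a $2$-complex $X_\PP$, and so presentations can be compared up to homotopy equivalence ($\simeq$) or simple homotopy equivalence ($\simeq_s$). Algebraic methods naturally classify a larger collection of spaces. A connected CW-complex $X$ is a \emph{D2 complex} if $H_i(\wt X)=0$ for $i>2$ and $H^3(X;M)=0$ for every finitely generated $\Z[\pi_1(X)]$-module $M$ \cite{Wa65}. A group has the \emph{D2 property} if each finite D2 complex with that fundamental group has the homotopy type of a finite $2$-complex. Wall's D2 problem asked whether this always holds. Counterexamples with infinite fundamental group have recently been given \cite{Op26,BBMN26}.

The classical test case among finite groups is the quaternion group $Q_{4n}$, with standard presentation $\PP_n^{\std}=\langle x,y\mid x^ny^{-2},xyxy^{-1}\rangle$. Call a balanced presentation for $Q_{4n}$ \emph{exotic} if it is not homotopy equivalent to $\PP_n^{\std}$. For $n\le5$, the D2 property holds and no presentation is exotic \cite{Jo03,Jo04}. Mannan--Popiel found an exotic presentation for $Q_{28}$ \cite{MP21}, which led to the D2 property for that group \cite{Ni21}. Hofmann--Nicholson \cite{HN25} then studied the presentations
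\[ \PP_n(n_1,\dots,n_k;m_1,\dots,m_k)=\langle x,y\mid x^ny^{-2},\ x^{n_1}yx^{m_1}y^{-1}\cdots x^{n_{k+1}}yx^{m_{k+1}}y^{-1}\rangle, \]
where $\sum n_i=\sum m_i=1$. They used the Mannan--Popiel presentation $\PP_n(2;-2)$ to prove the cases $6\le n\le 8$ of the following \cite[Conjecture 1.1]{HN25}.

\begin{conj}[Hofmann--Nicholson]
For each $n\ge2$: {\normalfont(a)} $Q_{4n}$ has the {\normalfont D2} property; {\normalfont(b)} the presentations $\PP_n(n_1,\dots,n_k;m_1,\dots,m_k)$ represent all homotopy types of balanced presentations for $Q_{4n}$.
\end{conj}

We will see that the relator $x^ny^{-2}$ cannot be kept fixed. Put $r=yxy^{-1}x$ and, for integers $k\ge1$ and $s$, define
\[ \QQ_n(k,s)=\langle x,y\mid y^2=r^{\,1-k(s-1)}x^n,\ \ xr^kx^{-1}=r^{k+1}\rangle. \]
This presents $Q_{4n}$ whenever $2k+1$ is coprime to $s^2-(-1)^n$ (Lemma \ref{l:presents}).

\subsection{Main results}

Our first result is a normal form, up to simple homotopy, for all D2 complexes over all quaternion groups.

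\begin{thmx}\label{t:A}
Let $n\ge2$ and let $X$ be a finite {\normalfont D2} complex with $\pi_1(X)\cong Q_{4n}$, so that $\chi(X)\ge1$.
\begin{enumerate}[\normalfont(i)]
\item If $\chi(X)=1$, then $X\simeq_s X_{\QQ_n(k,s)}$ for some $k \ge 1$ and some multiple $s$ of $2k+1$. For each $n$, only finitely many simple homotopy types occur.
\item If $\chi(X)=1+m>1$, then $X\simeq_s X_{\PP_n^{\std}}\vee mS^2$.
\end{enumerate}
\end{thmx}

The substance is in (i); for cancellation results such as (ii), see \cite{HK93,Ha19}. Theorem \ref{t:A} is a simple homotopy strengthening of part (a) of the conjecture. For part (b), the range reached in \cite{HN25} is the best possible.

\begin{thmx}\label{t:B}
For every $n\ge9$, there is a presentation $\QQ_n(k,s)$ for $Q_{4n}$ which is not homotopy equivalent to any $\PP_n(n_1,\dots,n_l;m_1,\dots,m_l)$. Hence the Hofmann--Nicholson conjecture holds for $Q_{4n}$ if and only if $n\le8$.
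\end{thmx}

For $n=9$, we show that their family realises exactly two homotopy types (Corollary \ref{c:36}). This contains \cite[Conjecture 1.2]{HN25}.

In \cite{HN25}, $\PP_n(2;-2)$ is shown to be exotic when $n$ is an odd multiple of one of $6,\dots,12$. We settle the remaining cases.

\begin{thmx}\label{t:C}
The presentation $\PP_n(2;-2)$ for $Q_{4n}$ is exotic if and only if $n\ge6$.
\end{thmx}

Finally, we answer \cite[Question 1.3]{HN25}. This also shows that the classification in Theorem~\ref{t:A} is strictly finer than the homotopy classification.

\begin{thmx}\label{t:D}
There are two presentations for $Q_{180}$ of the form $\PP_{45}(n_1,\dots,n_k;m_1,\dots,m_k)$ which are homotopy equivalent but not simple homotopy equivalent.
\end{thmx}

The possibility of infinitely many simple homotopy types within one homotopy type, raised in \cite{HN25}, is excluded for $Q_{4n}$ by Theorem \ref{t:A}. We do not decide whether simple homotopy equivalent presentations for $Q_{4n}$ are Andrews--Curtis equivalent.

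\subsection{Methods}

Johnson \cite{Jo03} and Nicholson \cite{Ni21,Ni20a} relate D2 complexes over $Q_{4n}$ to stably free modules. We refine this by keeping track of a stable basis. The based modules are described by ideles of reduced norm one, and $\QQ_n(k,s)$ realises every idele in a certain unipotent subgroup. Theorem \ref{t:A} then follows from the density of horocycles, which we deduce from mixing by the standard argument of Margulis. Using Baumslag--Solitar relations to force coprime finite orders is a familiar device; see, for example, \cite{BT07}.

In contrast, a presentation containing the relator $x^ny^{-2}$ gives an ideal of reduced norm $2$, and the orders $\Z[\zeta,j]$ have very few elements of that norm. We combine this with gluing and mass formula arguments of the kind used by Swan \cite{Sw83} and in \cite{Ni20b,HN25}. No machine computation is used.

\subsection*{Organisation of the paper}
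Section \ref{s:prelim} reduces simple homotopy classification to algebra. Theorem \ref{t:A} is proved in Section \ref{s:family}, and Theorems \ref{t:B}, \ref{t:C} and \ref{t:D} in Section \ref{s:regular}.

\section{Preliminaries}\label{s:prelim}

Throughout, $G=Q_{4n}$, $R=\Z G$ and $A=\Q G$. Modules are finitely generated left modules, and matrices act on the right of row vectors.

\subsection{Modules over $\Z Q_{4n}$}

Let $\DD=\{d: d\mid 2n,\ d\nmid n\}$. For $d\in\DD$, put $O_d=R/(\Phi_d(x))=\Z[\zeta_d]\oplus\Z[\zeta_d]y$ and $A_d=\Q\otimes O_d$. If $d>2$, then $A_d$ is a totally definite quaternion algebra over $\Q(\zeta_d+\zeta_d^{-1})$. Every other simple factor of $A$ is a field or a $2\times2$ matrix algebra over a field.

We use the following facts.
\begin{enumerate}[(F1)]
\item Stably free $R$-modules of rank at least two are free, and $\GL_2(R)\to K_1(R)$ is onto. For a semilocal ring, stably free modules are free and the units surject onto $K_1$ \cite{Ba68}.
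\item $SK_1(\Z Q_{4n})=0$ \cite[Theorem 14.2, Example 14.4]{Ol88}. Hence $\Wh(G)\to K_1(A)/{\pm G}$ is injective. The reduced norm is injective on $K_1(A)$.
\item Strong approximation: if a quaternion algebra over a number field is split at a place $v$, then its norm one group is dense in the norm one ideles away from $v$ \cite[Chapter 28]{Vo21}.
\end{enumerate}

A \emph{based module} is a stably free module with a stable basis in the sense of \cite{Mi66}. An isomorphism of based modules, or an equivalence of based complexes, is \emph{simple} if its torsion in $\Wh(G)$ vanishes. By (F1), a based module of rank $m\ge2$ is simply isomorphic to $R^m$.

\subsection{D2 complexes and based modules}

Let $R^2\xrightarrow{\partial_2}R^2\xrightarrow{\partial_1}R$ be the cellular chain complex of $\langle x,y\mid y^2x^{-n},r\rangle$. In these bases, the periodic resolution of \cite[p.\ 253]{CE56} becomes
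\[ D=(R\xrightarrow{\ e\ }R^2\xrightarrow{\partial_2}R^2\xrightarrow{\partial_1}R),\qquad e=(x-1,\ y-x). \]
Thus $H_1(D)=H_2(D)=0$ and $H_3(D)=\Z\Sigma$, where $\Sigma=\sum_{g\in G}g$.

Call an $(m+2)\times2$ matrix $T$ over $R$ \emph{admissible} if $\sm{T\\e}\colon R^{m+3}\to R^2$ is onto. Let $P_T$ be the kernel, based so that $0\to P_T\to R^{m+3}\to R^2\to0$ has trivial torsion, and put
\[ C_T=(R^{m+2}\xrightarrow{T\partial_2}R^2\xrightarrow{\partial_1}R). \]
A presentation for $G$ on the generators $x,y$ has chain complex $C_T$, where the rows of $T$ express its relators in terms of $y^2x^{-n}$ and $r$ in the relation module $\ker\partial_1$.

\begin{prop}\label{p:based}
\begin{enumerate}[\normalfont(i)]
\item If $X$ is a finite {\normalfont D2} complex with $\pi_1(X)=G$, then $C_*(\wt X)$ is simply equivalent to some $C_T$ with $m=\chi(X)-1\ge0$.
\item If $P_T$ and $P_{T'}$ are (simply) isomorphic, then there is a (simple) equivalence $C_T\to C_{T'}$ inducing the identity on $H_0$.
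\item There is a surjection $P_T\to H_2(C_T)$ whose kernel lies in $\Sigma P_T$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Rational homology shows that $\chi(X)\ge1$. Choose a chain map from $(R^2\xrightarrow{\partial_1}R)$ to $C_*(\wt X)$ inducing the identity on $H_0$. Its cone has homology $Q$ concentrated in degree two, and has vanishing third cohomology. By \cite[Lemma 2.1]{Wa65}, $Q$ is projective, and so the cone is equivalent to $Q$ placed in degree two. Hence $Q$ is stably free of rank $\chi(X)+1$, and $C_*(\wt X)\simeq(Q\to R^2\to R)$. By (F1), $Q$ has a basis for which this equivalence is simple. Lifting the surjection $Q\to\ker\partial_1\cong R^2/Re$ to $R^2$ gives $T$.

(ii) Write $P=P_T$ and split $R^{m+3}=R^2\oplus P$. The last basis vector becomes $(e,p)$ for some $p\in P$. So an elementary expansion of $C_T$ is simply isomorphic to
\[ R\xrightarrow{(e,p)}R^2\oplus P\xrightarrow{(\partial_2,0)}R^2\xrightarrow{\partial_1}R. \]
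Since $e$ has augmentation zero, $p$ is primitive in $\Z\otimes_RP\cong\Z^{m+1}$. Define $p'\in P'=P_{T'}$ in the same way, and let $f\colon P\to P'$ be an isomorphism.

Simple automorphisms of $P'$ act transitively on the primitive vectors of $\Z\otimes_RP'$: use $\pm1$ if $m=0$, and use $\GL_{m+1}(\Z)$ if $m\ge1$, when $P'$ is free. So we may assume that $p'-f(p)\in IP'$, where $I=(x-1)R+(y-x)R$ is the augmentation ideal. Then $p'-f(p)=h(e)$ for some $h\colon R^2\to P'$. The map $(v,w)\mapsto(v,f(w)+h(v))$ in degree two gives an isomorphism of complexes with the same torsion as $f$.

(iii) Project onto the first $m+2$ coordinates. The kernel is $0\oplus\Z\Sigma$, which is fixed by $G$. As $P_T$ is projective, its fixed submodule is $\Sigma P_T$.
\end{proof}

If $Y$ is a $2$-complex and $\pi_1(Y)=\pi_1(X)$, then every chain map $C_*(\wt Y)\to C_*(\wt X)$ inducing the identity on $H_0$ is realised, up to chain homotopy, by a map $Y\to X$ (see \cite{MW50,Jo03}). So the (simple) equivalences above give (simple) homotopy equivalences whenever the source is a presentation complex.

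\subsection{Ideles}

Write $R_p=\Z_p\otimes R$, $\wh R=\prod_pR_p$ and $\wh A=\Q\otimes\wh R$. A superscript $1$ denotes the group of units of reduced norm one. For $g\in\wh A^\times$, let $P(g)=A\cap\wh Rg$ be the lattice with completions $R_pg_p$.

Let $P$ be a based module of rank one. An embedding $P\to A$ is \emph{normalised} if the induced isomorphism $\Q\otimes P\to A$ has trivial torsion in $K_1(A)/{\pm G}$.

\begin{lemma}\label{l:idele}
Every based module of rank one has a normalised embedding with image $P(g)$ for some $g\in\wh A^1$. The double coset $\wh R^1gA^1$ determines the module up to simple isomorphism.
\end{lemma}

\begin{proof}
Since $A^\times\to K_1(A)$ is onto, any embedding can be normalised by right multiplication by an element of $A^\times$. Write the completions of the image as $R_pg_p$, with $g_p=1$ for almost all $p$. Up to $\pm G$, the class of $g_p$ in $K_1(\Q_pG)$ is the image of the torsion of the corresponding isomorphism $R_p\to \Z_p\otimes P$. It is therefore the class of an element of $R_p^\times$. Multiplying $g_p$ on the left by the inverse of this unit makes its reduced norm one.

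Next, $P(hg\gamma)=P(g)\gamma$ for $h\in\wh R^1$ and $\gamma\in A^1$. Right multiplication by $\gamma$ between two normalised images has trivial torsion in $K_1(A)/{\pm G}$, and so is simple by (F2).
\end{proof}

\section{A two-parameter family of presentations}\label{s:family}

\subsection{The presentations and their modules}

Put $j=1-k(s-1)$. We take the relators of $\QQ_n(k,s)$ to be $y^2x^{-n}r^{-j}$ and $xr^kx^{-1}r^{-k-1}$.

\begin{lemma}\label{l:presents}
If $\gcd(2k+1,s^2-(-1)^n)=1$, then $\QQ_n(k,s)$ presents $G$ on the generators $x,y$.
\end{lemma}

\begin{proof}
It suffices to deduce $r=1$ from the relations. Using $yxy^{-1}=rx^{-1}$ and $y^2=r^jx^n$, we get
\[ yry^{-1}=(y^2xy^{-2})(yxy^{-1})=r^jxr^{1-j}x^{-1}=r^{j+(k+1)(s-1)}=r^s. \]
Conjugating $xr^kx^{-1}=r^{k+1}$ by $y$ now gives $xr^{s(k+1)}x^{-1}=r^{sk}$. Hence
\[ r^{sk^2}=xr^{sk(k+1)}x^{-1}=r^{s(k+1)^2}. \]
So $yr^{2k+1}y^{-1}=r^{s(2k+1)}=1$, and $r^{2k+1}=1$. As $k$ is invertible modulo $2k+1$, it follows that $xrx^{-1}=r^{-1}$. Finally, $r^{s^2}=y^2ry^{-2}=r^{(-1)^n}$, and the hypothesis gives $r=1$.
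\end{proof}

Put $\alpha=kx-(k+1)$, $\bar\alpha=y\alpha y^{-1}$ and $\beta=y-s$. The element $\alpha$ divides the non-zero integer $\Delta=(k+1)^{2n}-k^{2n}$, and so is invertible in $A$.

\begin{lemma}\label{l:module}
Under the hypothesis of Lemma \ref{l:presents}, the based module of $\QQ_n(k,s)$ has a normalised embedding with image $J\bar\alpha^{-1}$, where $J=\{\mu\in R:\mu\beta\in R\alpha\}$.
\end{lemma}

\begin{proof}
Here $T=\sm{1&-j\\0&\alpha}$, and
\[ e-(x-1)(1,-j)+(s-1)(0,\alpha)=(0,\beta). \]
So elementary operations identify $P_T$, as a based module, with the kernel of $R^2\to R$, $(\nu,\mu)\mapsto\nu\alpha+\mu\beta$. The embedding $(\nu,\mu)\mapsto\mu\bar\alpha^{-1}$ has the stated image. Its torsion is the class of $\sm{\alpha&0\\ \beta&\bar\alpha^{-1}}$, which is trivial because $\alpha$ and $\bar\alpha$ are conjugate.
\end{proof}

\subsection{Unipotent ideles}

For the $d\in\DD$ with $d>2$, fix distinct primes $\ell_d\equiv1\bmod 2n$ and primitive $d$th roots of unity $\omega_d\in\Z_{\ell_d}$. The assignment
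\[ x\mapsto\diag(\omega_d,\omega_d^{-1}),\qquad y\mapsto\sm{0&1\\-1&0} \]
identifies $M_2(\Z_{\ell_d})$ with a direct factor of $R_{\ell_d}$, which we call \emph{distinguished}. It corresponds to one place of the centre of $A_d$. Let $U_d\le\SL_2(\Q_{\ell_d})\le\wh A^1$ be the group of matrices $\sm{1&c\\0&1}$ at that place, and let $U=\prod_dU_d$.

\begin{prop}\label{p:realise}
For each $u\in U$, there are $k\ge1$ and $s\in(2k+1)\Z$ such that the based module of $\QQ_n(k,s)$ has normalised image $P(u)$.
\end{prop}

\begin{proof}
Let $c_d\in\Q_{\ell_d}$ be the upper right entries of $u$. Since $\omega_d-1$ is an $\ell_d$-adic unit, we can choose $k\ge1$ such that, for all $d$, the non-zero number $a_d=k\omega_d-(k+1)$ satisfies
\[ a_d\in\ell_d\Z_{\ell_d},\qquad a_dc_d\in\Z_{\ell_d}. \]
If $\omega\ne\omega_d$ is another $2n$th root of unity in $\Z_{\ell_d}$, then $k\omega-(k+1)\equiv k(\omega-\omega_d)$ is a unit. In particular, $b_d=k\omega_d^{-1}-(k+1)$ and $2k+1$ are $\ell_d$-adic units, and $\alpha$ is a unit in the complement of the distinguished factor of $R_{\ell_d}$.

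Let $\Delta'$ be the largest divisor of $\Delta$ prime to all the $\ell_d$. Then $2k+1$ divides $\Delta'$. Choose $s$ with
\[ s\equiv0\bmod\Delta',\qquad s\equiv-a_dc_d/b_d\bmod a_d\Z_{\ell_d}\quad\text{for all }d. \]
Lemmas \ref{l:presents} and \ref{l:module} apply, and it remains to compute $J\bar\alpha^{-1}$ locally.

Away from the distinguished factors, we have $s\in R_p\alpha$. There $J_p=R_p\alpha y^{-1}=R_p\bar\alpha$, as required. In a distinguished factor, omitting the subscript $d$, we have
\[ \alpha=\diag(a,b),\qquad\bar\alpha=\diag(b,a),\qquad\beta=\sm{-s&1\\-1&-s}. \]
A matrix lies in the completion of $J$ if and only if each row $(\mu_1,\mu_2)$ satisfies $s\mu_1+\mu_2\in a\Z_\ell$. So the completion of $J\bar\alpha^{-1}$ is
\[ M_2(\Z_\ell)\sm{1&-s\\0&a}\bar\alpha^{-1}=M_2(\Z_\ell)\sm{1&-sb/a\\0&1}=M_2(\Z_\ell)\sm{1&c\\0&1}.\qedhere \]
\end{proof}

\begin{prop}\label{p:dense}
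We have $\wh A^1=\wh R^1UA^1$, and $\wh R^1\backslash\wh A^1/A^1$ is finite.
\end{prop}

\begin{proof}
The group $\wh R^1$ contains a product of compact open subgroups $K$, one for each simple factor of $A$, so we may treat the factors separately. A field contributes the trivial group, and a matrix algebra contributes one double coset by (F3).

Consider $A_d$ with $d>2$, and put $\ell=\ell_d$. The space $Y=A_d^1\backslash\wh A_d^1$ is compact, since $A_d$ is a division algebra. It has an invariant probability measure and finitely many $K$-orbits, each of positive measure. This proves finiteness.

The distinguished subgroup $\SL_2(\Q_\ell)$ is normal in $\wh A_d^1$, and $A_d^1\SL_2(\Q_\ell)$ is dense by (F3). So $\SL_2(\Q_\ell)$ acts ergodically on $Y$. The Howe--Moore theorem \cite{HM79} says that the matrix coefficients of a unitary representation of $\SL_2(\Q_\ell)$ without invariant vectors vanish at infinity. Put $\delta=\diag(\ell,\ell^{-1})$. It follows that, for some $i\ge0$, we have $W\delta^i\cap W'\neq\emptyset$ for all $K$-orbits $W,W'$.

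We may assume that $K$ is the product of a principal congruence subgroup of $\SL_2(\Z_\ell)$ with a group at the other places. An element of this congruence subgroup is the product of an upper unipotent element and a lower triangular element of the same subgroup. Hence $\delta^{-i}K\delta^i\subseteq U_dK$. Taking $W=A_d^1\delta^{-i}K$ shows that $A_d^1U_dK$ meets every $K$-orbit. Thus $A_d^1U_dK=\wh A_d^1$, and we take inverses.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:A}]
By Proposition \ref{p:based}, $C_*(\wt X)$ is simply equivalent to some $C_T$, and it suffices to find a presentation whose based module is simply isomorphic to $P_T$. If $m\ge1$, all based modules of rank $m+1$ are simply isomorphic, which proves (ii). If $m=0$, Lemma \ref{l:idele} associates to $P_T$ a double coset. By Proposition \ref{p:dense}, there are finitely many double cosets and each meets $U$. Proposition \ref{p:realise} now gives (i).
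\end{proof}

The same two propositions give the following.

\begin{corollary}\label{c:all}
For every $g\in\wh A^1$, there is a presentation $\QQ_n(k,s)$ for $G$ with $P_T\cong P(g)$.
\end{corollary}

\section{Regular presentations}\label{s:regular}

Following \cite{HN25}, a presentation $\langle x,y\mid x^ny^{-2},\rho\rangle$ is \emph{regular} if it presents $G$ on the generators $x,y$. If $\PP_n(n_1,\dots,n_k;m_1,\dots,m_k)$ presents $Q_{4n}$, then it is regular. Conversely, each regular presentation is $Q$-equivalent, and hence simple homotopy equivalent, to one of this form \cite[Corollary 3.8, Theorem 3.1]{HN25}.

\subsection{The ideal of a regular presentation}

Put $\Lambda=R/(x^n+1)$, $\ZZ=\Z[x]/(x^n+1)$ and $z=x^{-1}y$. Then $\Lambda=\ZZ\oplus\ZZ z$, with $z^2=-1$ and $za=\bar az$, where $\bar x=x^{-1}$. The norm $N(a+bz)=a\bar a+b\bar b$ is multiplicative and takes central values. We use it also on each $O_d$. In the basis $1,x,\dots,x^{n-1}$, the constant coefficient of $a\bar a$ is the sum of the squares of the coefficients of $a$.

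We identify $\Lambda/\Lambda(z-1)$ with the ring $S=\F_2[x]/(x^n-1)$, on which $z$ acts by conjugation. For $\lambda\in S$, put
\[ J_\lambda=\{a+bz\in\Lambda: a\lambda+b\bar\lambda=0\text{ in }S\}. \]
This is the annihilator of $\lambda$. It contains $2\Lambda$, and $J_\lambda g=J_{g^{-1}\lambda}$ for $g\in G$.

A regular presentation $\PP$ has matrix $T=\sm{-1&0\\ \nu&\lambda}$. We also write $\lambda$ for the image of this entry in $S$, and call it the \emph{parameter} of $\PP$. The module $P_T$ is isomorphic to the kernel of the split surjection
\begin{equation}\label{e:row}
R^2\to R,\qquad(\mu,\mu')\mapsto\mu\lambda+\mu'x(z-1).
\end{equation}
In $\Lambda$, we have $\Sigma=0$ and $z-1$ is not a zero divisor. So Proposition \ref{p:based}(iii) shows that the coefficient $\mu$ of the second $2$-cell gives an isomorphism
\begin{equation}\label{e:J}
\Lambda\otimes_R\pi_2(X_\PP)\cong J_\lambda.
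\end{equation}
In the same way, the image of $J_\lambda$ in $O_d$ is isomorphic to $O_d\otimes_R P_T$, and consists of those $a+bz$ with $a\lambda+b\bar\lambda\equiv0\bmod2$.

Since $x^n$ is the only involution in $G$, the group $\Aut(G)$ acts on $\Lambda$. If $X\simeq X_\PP$, then \eqref{e:J} gives $\Lambda\otimes_R\pi_2(X)\cong\theta(J_\lambda)$ for some $\theta\in\Aut(G)$. For $n\ge3$, every $\theta$ has the form $x\mapsto x^c$, $z\mapsto x^iz$ with $\gcd(c,2n)=1$.

The next lemma is the source of all our restrictions. It is an analogue, for norm $2$, of the description of $O_d^\times$ in \cite[Lemma 7.5]{MOV83}.

\begin{lemma}\label{l:two}
Let $n\ge3$, $d\in\DD$ and $\theta\in\Aut(G)$, and let $\lambda$ be the parameter of a regular presentation. Suppose that the image of $\theta(J_\lambda)$ in $O_d$ is $O_d\gamma$, where $\gamma=a+bz$. Then $N(\gamma)$ is twice a unit, and one of the following holds:
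\begin{enumerate}[\normalfont(I)]
\item $ab=0$;
\item $\gamma=a(1+\xi z)$, where $a\in\Z[\zeta_d]^\times$ and $\xi$ is a power of $\zeta_d$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $\theta=1$. Over $O_d$, the kernel of \eqref{e:row} has a basis $(\gamma,\gamma')$. Together with a preimage of $1$, it forms the rows of an invertible matrix $E$, and
\[ E\sm{\lambda&1\\x(z-1)&0}=\sm{0&\gamma\\1&*}. \]
Take reduced norms, or norms of determinants if $d=2$. As $N(z-1)=2$, we find that $N(\gamma)$ is twice a unit.

Suppose $ab\ne0$. Taking the product over the complex embeddings $\sigma$ of $\Q(\zeta_d)$ gives
\[ 2^{\varphi(d)}=\prod_\sigma(|\sigma a|^2+|\sigma b|^2)\ \ge\ 2^{\varphi(d)}\prod_\sigma|\sigma a|\prod_\sigma|\sigma b|\ \ge\ 2^{\varphi(d)}. \]
So $a$ and $b$ are units, and $|\sigma a|=|\sigma b|$ for all $\sigma$. By Kronecker's theorem, $b/a$ is a root of unity. It is a power of $\zeta_d$ because $d$ is even.
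\end{proof}

\subsection{A criterion for exotic presentations}

\begin{prop}\label{p:criterion}
Let $n \ge 3$. If a regular presentation with parameter $\lambda$ is homotopy equivalent to $\PP_n^{\std}$, then $\lambda=x^i\bar\lambda$ in $S$ for some $i$.
\end{prop}

\begin{proof}
The hypothesis implies that $J_\lambda$ is free, say $J_\lambda=\Lambda(a+bz)$. Apply Lemma \ref{l:two} for each $d\in\DD$. In $\Z[\zeta_d]$, the product $ab$ is zero in case (I) and a unit in case (II). If $d,pd\in\DD$ with $p$ prime, then $\Phi_d$ and $\Phi_{pd}$ lie in a common maximal ideal of $\Z[x]$. Hence the same case occurs for all $d\in\DD$.

The least $d\in\DD$ is a power of $2$, so that $\Z[\zeta_d]/2$ is local. Since \eqref{e:row} is onto, $\lambda$ and $\bar\lambda$ generate the unit ideal of this ring, and so both are units. In case (I), the equation $a\lambda+b\bar\lambda=0$ would give $a+bz\in2O_d$. This is impossible for an element whose norm is twice a unit.

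So case (II) holds for all $d$. Then $a\in\ZZ^\times$, and $q=b/a$ satisfies $q\bar q=1$. The constant coefficient shows that $q=\pm x^i$, and hence $\lambda=x^i\bar\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:C}]
There are no exotic presentations for $n\le5$ \cite{Jo03,Jo04}. Let $n\ge6$. The presentation $\PP_n(2;-2)$ is regular \cite{MP21}. In the relation module, its second relator is $1+x-x^3$ times the class of $xyxy^{-1}=xrx^{-1}$ \cite[Lemma 3.16]{HN25}. So its parameter is $x(1+x+x^3)$.

If it were not exotic, Proposition \ref{p:criterion} would give a reflection $t\mapsto i-t$ of $\Z/n$ preserving $\{0,1,3\}$. Such a reflection fixes one of these points and exchanges the other two. Thus $0\equiv4$, $2\equiv3$ or $6\equiv1\bmod n$, contrary to $n\ge6$.
\end{proof}

\subsection{Homotopy types with no regular presentation}

Let $n\ge9$. For $g\in\wh A^1$, let $L(g)\cong\Lambda\otimes_RP(g)$ be the image of $P(g)$ in $\Q\Lambda$. Call $g$ \emph{regular} if $L(g)\gamma=\theta(J_\lambda)$ for some $\gamma\in\Q\Lambda^\times$, some $\theta\in\Aut(G)$ and some parameter $\lambda$. By Corollary \ref{c:all}, Proposition \ref{p:based}(iii) and \eqref{e:J}, Theorem \ref{t:B} will follow once we find an idele $g$ which is not regular.

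Suppose that $g$ is supported at an odd prime $p$, and that its component in each $\Z_p\otimes O_d$ is a unit. Then $L(g)$ has image $O_d$ in every $A_d$. If $g$ is regular, it follows that
\begin{equation}\label{e:glue}
\text{each component $\gamma_d$ is as in Lemma \ref{l:two}, and }\ g_p\gamma\in(\Z_p\otimes\Lambda)^\times.
\end{equation}
The last assertion holds because $2\Lambda\subseteq\theta(J_\lambda)\subseteq\Lambda$.

\begin{lemma}\label{l:glue}
Let $p$ be an odd prime with $d,pd\in\DD$. There is a non-regular idele in each of the following cases:
\begin{enumerate}[\normalfont(i)]
\item $d=2$ and $p\ge11$;
\item $d=4$ and $p\ge5$, or $d\in\{8,16\}$, or $(d,p)\in\{(10,3),(14,3),(14,5)\}$;
\item $(d,p)\in\{(12,3),(10,5),(14,7)\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B=\F_p[x]/(\Phi_d)$. Since $\Phi_{pd}$ is a power of $\Phi_d$ modulo $p$, the ring $B\oplus Bz$ is a common quotient of $O_d$ and $O_{pd}$. Suppose that $q\in B$ satisfies $1+q\bar q=c\bar c$ with $c\in B^\times$, and put $u=c^{-1}(1+qz)$. Any lift of $u$ to $\Z_p\otimes O_{pd}$ has norm congruent to $1$ modulo the radical. As $p$ is odd, we can divide by a central square root to obtain a lift of norm one. Let $g$ be the idele with this component, and with all other components $1$.

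If $g$ is regular, then \eqref{e:glue} gives $u=\gamma_d\gamma_{pd}^{-1}$ in $B\oplus Bz$. If both factors are of type (I), then $q=0$. If exactly one is, then the two coefficients of $u$ have the same norm, so that $q\bar q=1$. Otherwise, write $\gamma_d=a_1(1+\xi_1z)$ and $\gamma_{pd}=a_2(1+\xi_2z)$, and put $\eta=\xi_1\bar\xi_2$. Then
\[ 2u=a_1a_2^{-1}(1+\eta)+a_1\bar a_2^{-1}\xi_2(\eta-1)z. \]
By Kronecker's theorem, $a_2/\bar a_2$ is a root of unity. So in all cases
\begin{equation}\label{e:forbidden}
q\bar q=1\quad\text{or}\quad q=\xi\,\frac{1-\eta}{1+\eta}\quad\text{with }\xi,\eta\in\langle x\rangle\text{ and }1+\eta\in B^\times.
\end{equation}
It remains to find $q$ for which $1+q\bar q$ is the norm of a unit and \eqref{e:forbidden} fails.

(i) Here $B=\F_p$, and \eqref{e:forbidden} says that $q\in\{0,\pm1\}$. Take $q=3/4$ and $c=5/4$.

(ii) Here $p\nmid d$, so $B$ is \'etale of degree two over its fixed ring $B^+$, a product of finite fields. The norm $B\to B^+$ is therefore onto. So $1+q\bar q$ can be any unit of $B^+$, and every such unit is a norm. Under \eqref{e:forbidden}, $q\bar q$ is $1$ or $(2-\eta-\bar\eta)/(2+\eta+\bar\eta)$ with $\eta\ne-1$. This allows at most $d/2+1$ values, and at most $d/2$ if $4\mid d$. In each case $B^+$ has more units than this:
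\[
\begin{array}{c|cccccc}
(d,p)&(4,\,\ge5)&(8,3)&(8,\,\ge5)&(16,\,\ge3)&(10,3)&(14,\,3\text{ or }5)\\ \hline
\text{values, at most}&2&4&4&8&6&8\\
\text{units, at least}&4&8&16&16&8&26
\end{array}
\]
Indeed, $B^+=\F_9$ for $(8,3)$ and $(10,3)$, and $B^+=\F_{27}$ for $(14,3)$. Elsewhere we use $|(B^+)^\times|\ge(p-1)^{\varphi(d)/2}$.

(iii) Take $q$ nilpotent. Then $1+q\bar q$ is the square of a self-conjugate unit, and \eqref{e:forbidden} can only hold in its second form, with $\eta^p=1$. If $d=2p$, then $B=\F_p[\pi]/(\pi^{p-1})$ with $\pi=1+x$. These values of $q$ are zero or unit multiples of $\pi$, so we take $q=\pi^2$.

If $d=12$, then the nilradical of $B=\F_3[x]/(x^2+1)^2$ has nine elements, and multiplication by $x^4$ fixes each of them. Inverting $\eta$ only changes the sign of $(1-\eta)/(1+\eta)$. So at most five nilpotent elements satisfy \eqref{e:forbidden}.
\end{proof}

\begin{lemma}\label{l:nine}
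If $n$ is odd and $9\mid n$, then there is a non-regular idele.
\end{lemma}

\begin{proof}
Let $u=(4+3z)/5$. Let $g$ be supported at $3$, with component $u$ for $d=6,18$ and component $1$ otherwise. Suppose that $g$ is regular. Project \eqref{e:glue} to $R_3/(x^9+1)$ and multiply by the unit $u^{-1}$. This gives
\[ (u^{-1}\gamma_2,\gamma_6,\gamma_{18})=a+bz,\qquad a,b\in\Z_3[x]/(x^9+1). \]
We have $\gamma_2=\pm1\pm z$, so $5u^{-1}\gamma_2$ is $\pm(7+z)$ or $\pm(1-7z)$. Since $\Z_3[x]/(x^9+1)$ is local, $a$ and $b$ are units. The quotient $q=b/a$ has $q(-1)\in\{1/7,-7\}$, and so $q(-1)\not\equiv\pm1\bmod9$.

On the other hand, $\gamma_6$ and $\gamma_{18}$ must be of type (II), so $q(\zeta_6)$ and $q(\zeta_{18})$ are roots of unity. Choose $i$ such that $q'=x^iq$ has $q'(\zeta_{18})=1$. Since $\Phi_{18}(\zeta_6)=3$, we have $q'(\zeta_6)\equiv1\bmod3$, which forces $q'(\zeta_6)=1$. Hence $\Phi_6\Phi_{18}$ divides $q'-1$. Evaluating at $-1$ gives $q'(-1)\equiv1\bmod9$, a contradiction.
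\end{proof}

\begin{lemma}\label{l:mass}
If $16\mid n$, then there is a non-regular idele.
\end{lemma}

\begin{proof}
Let $d=2t$ be the least element of $\DD$, so that $t\ge16$ is a power of $2$, and put $f=t/2$. We have $\Z[\zeta_d]/2=\F_2[C_t]$, and every parameter is a unit in this local ring. The image of $J_\lambda$ in $O_d$ is
\[ I_q=\{a+bz:a\equiv qb\bmod2\},\qquad q=\bar\lambda/\lambda. \]
The ring $\F_2[C_t]$ has $2^{t-1}$ units, of which $2^f$ are self-conjugate. So the quotients $\bar\lambda/\lambda$ of units form a group $H$ of order $2^{f-1}$, which contains $x^2$. The image of $\theta(J_\lambda)$ is some $I_q$ with $q\in H\cup xH$. Moreover $I_qx=I_{qx^2}$, and $x^2$ has order $f$. Hence regular ideles give at most $2^f/f$ isomorphism classes of $O_d$-modules.

Let $\Gamma\supseteq O_d$ be a maximal order. The centre $F$ of $A_d$ has degree $f$ and discriminant $d_F=t^f/2$. As $g$ varies in $\wh A^1$, the modules $\Gamma\otimes_RP(g)$ represent all left ideal classes of $\Gamma$ whose reduced norm is trivial in the narrow class group of $F$.

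The mass of a set of ideal classes is a sum of reciprocals of positive integers, one for each class. By Eichler's formula \cite[Theorem 26.1.5]{Vo21}, the total mass is at least $2h_F\zeta_F(2)d_F^{3/2}(2\pi)^{-2f}$. It is divided equally among the $h_F^+$ narrow classes \cite[Section 5]{KN17}. By Weber's theorem that the totally positive units of $F$ are squares, $h_F^+=h_F$. So the number of classes $\Gamma\otimes_RP(g)$ is at least
\[ \frac{2d_F^{3/2}}{(2\pi)^{2f}}=\frac1{\sqrt2}\Bigl(\frac{t^{3/2}}{4\pi^2}\Bigr)^{f}. \]
For $t=16$ this exceeds $33$, whereas $2^f/f=32$. For $t\ge32$ it exceeds $4^f/\sqrt2>2^f/f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:B}]
The conjecture holds for $n\le8$ by \cite{Jo03,Jo04,HN25}. Let $n=2^vm\ge9$ with $m$ odd, so that $\DD=\{2^{v+1}m':m'\mid m\}$. We find a non-regular idele in each case.

If $v\ge4$, use Lemma \ref{l:mass}. If $v=2$ or $3$, then $m>1$ and Lemma \ref{l:glue} applies with $d=2^{v+1}$. If $v=1$, then either $m$ has a prime factor $p\ge5$ and we take $d=4$, or $9\mid m$ and we take $(d,p)=(12,3)$.

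Let $v=0$. If $m$ has a prime factor $p\ge11$, take $d=2$. Otherwise $m$ is divisible by one of $9,15,21,35,25,49$. The first case is Lemma \ref{l:nine}. The others are covered by $(d,p)=(10,3)$, $(14,3)$, $(14,5)$, $(10,5)$, $(14,7)$ respectively.
\end{proof}

\subsection{Presentations for $Q_{36}$}

For odd $n$, no information is lost in passing to $\Lambda$. Results of this kind are due to Swan \cite{Sw83}; we include a proof of the form that we need.

\begin{lemma}\label{l:odd}
Let $n$ be odd. Two regular presentations whose ideals $J_\lambda$ are isomorphic are homotopy equivalent.
\end{lemma}

\begin{proof}
By Proposition \ref{p:based} and Lemma \ref{l:idele}, it suffices to show that $\Lambda\otimes P(g)\cong\Lambda\otimes P(g')$ implies $P(g)\cong P(g')$ for $g,g'\in\wh A^1$. Put $R_+=R/(x^n-1)$ and $A=A_+\times\Q\Lambda$, and write $g=(g_+,g_-)$. The ring $R$ is the pullback of $R_+$ and $\Lambda$ over $R_+/2=\Lambda/2$. As $n$ is odd, $\Z_2\otimes R_+$ is the product of $\Z_2[C_2]$ with rings $M_2(W)$, where each $W$ is unramified over $\Z_2$.

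By hypothesis, there is $\gamma_-\in\Q\Lambda^\times$ such that $h=g_-\gamma_-(g'_-)^{-1}\in\wh\Lambda^\times$. Then $\varepsilon=N(\gamma_-)=N(h)$ is a central unit of $\Lambda$. Replacing $\gamma_-$ by $\varepsilon^i\gamma_-$ replaces $\varepsilon$ by $\varepsilon^{2i+1}$. Since $S^\times$ has odd order, we may assume $\varepsilon\equiv1\bmod2$.

Choose $w\in\{1,y\}$ with the same image as $h$ in $\F_2[C_2]$. Then $w^{-1}h$ has determinant one in each $M_2(W/2)$, so it is congruent modulo $2$ to some $h_+\in\wh R_+^1$. By (F3), there is $\gamma_+\in wA_+^1$ with $g_+\gamma_+(g'_+)^{-1}$ as close as we wish to $wh_+$. Then $\gamma=(\gamma_+,\gamma_-)$ satisfies $g\gamma(g')^{-1}\in\wh R^\times$, and so $P(g)\gamma=P(g')$.
\end{proof}

\begin{corollary}\label{c:36}
Every regular presentation for $Q_{36}$ is homotopy equivalent to exactly one of $\PP_9^{\std}$ and $\PP_9(2;-2)$.
\end{corollary}

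\begin{proof}
Here $S=\F_2\times\F_4\times\F_{64}$, and conjugation preserves each factor, so every parameter is a unit. The ideal $J_\lambda$ depends only on the class of $\lambda$ in $\F_4^\times\times\F_{64}^\times/\F_8^\times$, a group of order $27$. On this group, $x$ acts as translation by an element of order $9$, and $z$ acts as inversion. So $G$ has two orbits, and there are at most two isomorphism classes of ideals. Now apply Lemma \ref{l:odd} and Theorem \ref{t:C}.
\end{proof}

\subsection{Presentations for $Q_{180}$}

We first construct regular presentations with prescribed parameters. The construction is a variant of \cite[Theorem 3.9]{HN25}.

\begin{lemma}\label{l:param}
Let $n$ be odd. Suppose that $\lambda\in S$ has augmentation $1$, and that $\lambda+\bar\lambda$ is non-zero in every field factor of $S$ where $x\neq1$. Then some regular presentation has parameter $x^iu\lambda$, with $u=\bar u\in S^\times$.
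\end{lemma}

\begin{proof}
Given $\mu\in\Z[x]$, let $w$ be a product of conjugates of $r^{\pm1}$ representing $\mu r$ in the relation module. Consider
\[ \langle x,y\mid x^ny^{-2},\ x^2y\,(wx)y^{-1}(wx)^{-1}\rangle. \]
In this group, $y^2$ is central and $x^2y$ is conjugate to $y$. Hence $(x^2y)^2=y^2$, that is, $yx^2y^{-1}=x^{-2}$. As $n$ is odd, $yxy^{-1}=x^{2n-1}$. So $r=x^{2n}$ is central, and therefore so is $w$. The second relation now reads $r=1$. Thus the presentation is regular, and its parameter is
\[ x^2+(x^2y-1)\mu=x^2+x^3\bar\mu+\mu\in S. \]

Write $x=t^2$ in $S$, with $t$ a power of $x$. The parameters obtained are the elements $t^3(t+\mu'+\bar\mu')$ with $\mu'\in S$. Equivalently, they are the $t^3\lambda'$ where $\lambda'$ has augmentation $1$ and $\lambda'+\bar\lambda'=t+\bar t$. By hypothesis, $u\lambda$ is such a $\lambda'$ for some self-conjugate unit $u$.
\end{proof}

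\begin{lemma}\label{l:torsion}
Let $n\ge3$. If regular presentations with parameters $\lambda_1,\lambda_2$ are simple homotopy equivalent, then $\theta(J_{\lambda_1})\gamma=J_{\lambda_2}$ for some $\theta\in\Aut(G)$ and $\gamma\in\Q\Lambda$ with $N(\gamma)=1$.
\end{lemma}

\begin{proof}
A simple homotopy equivalence induces some $\theta\in\Aut(G)$, and an isomorphism $J_{\lambda_1}\to J_{\lambda_2}$ of the form $\mu\mapsto\theta(\mu)\gamma$. We compare Reidemeister torsions over $\Q\Lambda$, using the bases of $H_2$ given by \eqref{e:J}. The norm $N$ induces a homomorphism on $K_1(\Q\Lambda)/{\pm G}$.

The subcomplex $\langle x,y\mid x^ny^{-2}\rangle$ is acyclic over $\Q\Lambda$. Its torsion has norm $\tau=N(1+y)/N(x-1)$, up to the convention on inverses. The basis of $H_2$ maps to the one remaining cell, so the torsion of each regular presentation also has norm $\tau$. Simplicity of the equivalence therefore gives $N(\gamma)=(\theta(\tau)/\tau)^{\pm1}$.

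Write $\theta(x)=x^c$ with $c>0$ prime to $2n$. Then $\tau/\theta(\tau)=N(u)$, where
\[ u=x^{(1-c)/2}(1+x+\dots+x^{c-1}) \]
is a central unit of $\Lambda$. We replace $\gamma$ by $u^{\pm1}\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:D}]
Let $n=45$. The ring $S$ has one field factor for each of the orders $1,3,5,9$ of $x$. It has two conjugate factors for order $15$, corresponding to primes $\fp,\bar\fp$ of $\ZZ$, and two for order $45$, corresponding to $\fq,\bar\fq$.

Let $\lambda_1$ be equal to $x$ in the first four factors, to $1$ at $\fp$ and $\fq$, and to $0$ at $\bar\fp$ and $\bar\fq$. Define $\lambda_2$ in the same way, with $\fq$ and $\bar\fq$ exchanged. By Lemma \ref{l:param}, there are regular presentations $\PP_1,\PP_2$ whose ideals are $J_1=J_{\lambda_1}$ and $J_2=J_{\lambda_2}$, up to right multiplication by powers of $x$. The $2$-adic components of these ideals for the orders $15$ and $45$ are
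\begin{equation}\label{e:types}
J_1:\ (\fp\oplus\bar\fp z,\ \fq\oplus\bar\fq z),\qquad J_2:\ (\fp\oplus\bar\fp z,\ \bar\fq\oplus\fq z).
\end{equation}
All their other local components agree.

\smallskip
\emph{The presentations are homotopy equivalent.} The element $-x^3$ generates a subring $\Z[C_{15}]$ of $\ZZ$. Define
\[ \gamma=\Bigl(-1,\,-1,\,-\tfrac{7+3\sqrt5}{2},\,\tfrac{1+\sqrt{-15}}{4}\Bigr)\in\Q\times\Q(\zeta_3)\times\Q(\zeta_5)\times\Q(\zeta_{15})=\Q[C_{15}]. \]
Each entry is a unit away from $2$. The entries reduce to $(-1,-1,1,1)$ at the primes over $3$, and all reduce to $-1$ at the primes over $5$. So $\gamma$ satisfies the congruences which define $\Z_3[C_{15}]$ and $\Z_5[C_{15}]$ inside their maximal orders. Hence $\gamma\in(\Z_p\otimes\Lambda)^\times$ for every odd $p$.

At $2$, the element $\gamma$ is a central unit in every component except the one for order $45$. There, for a suitable sign of $\sqrt{-15}$, it generates $\bar\fq\fq^{-1}$. By \eqref{e:types}, we have $J_1\gamma=J_2$. So $\PP_1\simeq\PP_2$ by Lemma \ref{l:odd}.

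\smallskip
\emph{The presentations are not simple homotopy equivalent.} Otherwise, Lemma \ref{l:torsion} gives $\theta(J_1)\gamma'=J_2$ with $N(\gamma')=1$. Since $2\in\theta(J_1)$, we can write $2\gamma'=a+bz\in J_2$. Then $a\bar a+b\bar b=4$, so the squares of the coefficients of $a$ and $b$ sum to $4$.

Suppose that four of these coefficients are $\pm1$. The equation $a\lambda_2+b\bar\lambda_2=0$ shows that, modulo $2$, each of $a$ and $b$ vanishes at a root of unity of order $45$. So neither has exactly one or two terms. Hence one of them is zero and the other, say $c$, has four terms. The same equation then shows that $c$ is divisible by both $x^9-1$ and $x^5-1$ in $S$. Its support in $\Z/9\times\Z/5$ meets each row and each column in an even number of points, and so is a rectangle. Thus $c=x^i(1+x^{i'})(1+x^{i''})$ with $i',i''\not\equiv0\bmod45$. This has no zero of order $45$, a contradiction.

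So there is a single coefficient $\pm2$, and $\gamma'\in G$. In \eqref{e:types}, right multiplication by an element of $G$ conjugates both of $\fp,\fq$ or neither. The same holds for $\theta$, because $\langle2\rangle\le(\Z/45)^\times$ is the preimage of $\langle2\rangle\le(\Z/15)^\times$. Hence $\theta(J_1)\gamma'\ne J_2$, which is a contradiction.

Finally, $\PP_1$ and $\PP_2$ are simple homotopy equivalent to presentations of the required form by \cite[Theorem 3.1]{HN25}.
\end{proof}

\end{document}
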